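\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\sL}{\mathsf{L}}
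\newcommand{\sM}{\mathsf{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\LG}{{}^LG}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Hecke eigensheaves for discrete Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split $p$-adic reductive group with compact center, and let $\phi$ be a discrete Langlands parameter, with arbitrary ramification and arbitrary monodromy. Assume that the semisimplification of $\phi$ is the Fargues--Scholze parameter of a generic tempered representation. We construct a Hecke eigensheaf on $\Bun_G$ with eigenvalue $\phi$, as conjectured by Fargues, and show that on the semistable locus it is a sum of shifts of discrete series representations. There is no restriction on $p$ or on the type of $G$.
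\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\Q_p$ with Weil group $W$, and let $G$ be a connected reductive $F$-group. An irreducible smooth representation $\pi$ of $G(F)$ should have a Langlands parameter $\phi\colon W\times\SL_2\to\LG$, and one would like to know how $\phi$ can be extracted from $\pi$. Chen, DeBacker and Tsai \cite{CDT} propose that its restriction to a deep ramification group can be read from a Moy--Prasad type. Fargues and Scholze \cite{FS} use Hecke operators on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve to construct a parameter $\varphi_\pi$, which should be the semisimplification $\phi^{\sss}$. Cotner and Feng \cite{CF} compute $\varphi_\pi$ on inertia for Yu's supercuspidal representations. Neither construction produces the monodromy, that is, the restriction of $\phi$ to $\SL_2$.

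Fargues \cite{Far16} conjectured that the whole of a discrete parameter $\phi$ is visible on $\Bun_G$: there should be a Hecke eigensheaf with eigenvalue $\phi$ whose stalks on the semistable locus are the discrete series attached to $\phi$. In this paper we construct such an eigensheaf from any generic tempered $\pi$ with $\varphi_\pi=\phi^{\sss}$.

\subsection*{A more detailed description}
Assume that $G$ is quasi-split with compact center. Fix a prime $\ell\ne p$ and an isomorphism of $\Lambda=\bar\Q_\ell$ with $\C$. The points of $\Bun_G$ are indexed by the Kottwitz set $B(G)$. A sheaf $A$ on $\Bun_G$ has a stalk $i_b^*A$ and a costalk $i_b^!A$ at each $b$, and these are complexes of smooth representations of $G_b(F)$, an inner form of a Levi subgroup. The semistable locus consists of the basic $b$, one in each connected component. For these, $G_b$ is an inner form of $G$. A representation $V$ of $\LG$ gives a Hecke transform $T_VA$, which is a sheaf with an action of $W$.

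The Harder--Narasimhan slope $\nu_b$ is a rational central cocharacter of $G_b$. An irreducible representation $\tau$ of $G_b(F)$ therefore has a \textbf{weight} $\wt(\tau)\in\R$, defined by $|\tau(\nu_b(t))|=|t|^{\wt(\tau)}$ for $t\in F^\times$, after clearing denominators.

Suppose $b$ is basic and $\pi$ is a discrete series representation of $G_b(F)$. A \textbf{square-integrable extension} of $\pi$ is a sheaf on the connected component of $b$ such that
\begin{itemize}
\item its stalk at $b$ is $\pi$, and
\item at every other point its stalk and costalk have finite length, the constituents of the stalk have positive weight, and those of the costalk have negative weight.
\end{itemize}
This is Casselman's criterion, with the unstable strata in the role of the Jacquet modules.

\subsection*{Statement of the main results}
Let $\phi$ be a discrete Langlands parameter. Its centralizer $S_\phi\subset G^\vee$ is finite. We write $\phi_\ell\colon W\to\LG(\Lambda)$ for the corresponding $\ell$-adic homomorphism, which includes the monodromy.

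\begin{theorem}\label{thm:L2}
Suppose $b\in B(G)$ and $\pi$ is an irreducible tempered representation of $G_b(F)$ with Fargues--Scholze parameter $\phi^{\sss}$. Then $b$ is basic, $\pi$ is a discrete series representation, and $\pi$ has a unique square-integrable extension $\cF_\pi$. The finite direct sums of shifts of these sheaves form a semisimple category that is stable under all Hecke operators.
\end{theorem}

\begin{theorem}\label{thm:main}
Suppose $\pi$ is a generic irreducible tempered representation of $G(F)$ with $\varphi_\pi=\phi^{\sss}$. There is a sheaf with $S_\phi$-action
\[
\cF_\phi=\bigoplus_{\delta\in\mathrm{Irr}(S_\phi)}\delta^*\otimes\cF_\delta
\]
on $\Bun_G$ with the following properties.
\begin{enumerate}
\item It is a Hecke eigensheaf with eigenvalue $\phi_\ell$. That is, for every finite set $J$ and every representation $V$ of $\LG^J$ there is a $W^J\times S_\phi$-equivariant isomorphism
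\[
T_V\cF_\phi\cong\cF_\phi\otimes(V\circ\phi_\ell^J),
\]
functorial in $J$ and $V$ and compatible with tensor products.
\item We have $\cF_1=\cF_\pi$. Every $\cF_\delta$ is nonzero and is a finite direct sum of sheaves $\cF_{\pi'}[n(\pi')]$, where the $\pi'$ are discrete series representations as in Theorem~\ref{thm:L2}.
\item The integer $n(\pi')$ depends only on $\pi'$. It is zero if $\pi$ and $\pi'$ are self-dual.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Kottwitz}
For every representation $V$ of $\LG$ there is a $W$-equivariant isomorphism
\[
T_V\cF_\pi\cong\bigoplus_\delta\cF_\delta\otimes\Hom_{S_\phi}(\delta,V\circ\phi_\ell).
\]
In particular, the action of $W$ on $T_V\cF_\pi$ is Frobenius-semisimple, and its monodromy filtration agrees with its weight filtration.
\end{corollary}

The basic stalks of $T_V\cF_\pi$ are a weight-truncated form of the cohomology of moduli spaces of local shtukas. Thus Corollary~\ref{cor:Kottwitz} has the shape of the Kottwitz conjecture. It retains the monodromy and does not pass to a Grothendieck group.

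\begin{remark}
Theorem~\ref{thm:main} is not all of Fargues' conjecture. We do not prove that $\cF_\phi$ is perverse, that all the $n(\pi')$ vanish, or that $\delta\mapsto\cF_\delta$ is a bijection onto an $L$-packet. The last two questions already arise for parameters without monodromy \cite[X.2]{FS}. We also assume that $\pi$ exists. This holds, for example, for the Steinberg parameter of every $G$, and for every $\phi$ when $G$ has a local Langlands correspondence that is compatible with \cite{FS} and whose discrete packets have generic members.
\end{remark}

\begin{remark}
Eigensheaves have been constructed for supercuspidal parameters in \cite{AL} for $\GL_n$, in \cite{BHN} for odd unitary groups, and in \cite[X.2]{FS} in general, given a representation with that parameter. Generic semisimple parameters are treated in \cite{Ham} and \cite{Cas}. None of these parameters has monodromy. For $\GL_n$ and certain classical groups, Hansen and Mann \cite{HM} derive the categorical Langlands conjecture from a compatibility with Eisenstein series and the known classical correspondence. Zhu's unipotent equivalence \cite{Zhu} concerns a schematic category, which is compared with $\Bun_G$ in \cite{GHILZ}. Our argument uses no classical correspondence.
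\end{remark}

\begin{remark}
Several ideas are borrowed. The sheaf $\cF_\pi$ is a weight truncation in the style of Morel \cite{Mor}. Lemma~\ref{lem:wall} is modeled on the window theorem \cite{HL}, and its induction resembles those of \cite{HHS} and \cite{Tak}. Dat \cite{Dat} studied a Lefschetz operator on the Drinfeld and Lubin--Tate towers. Lemma~\ref{lem:comm} is an analogue of the commutator relations of Liu and Wang \cite{LW,Liu} for curves. Section~\ref{sec:whit} is a case of the geometric Casselman--Shalika formula \cite{FGV,NP}, used in the spirit of \cite{FR}. The analogue of Lemma~\ref{lem:bounded} for function fields is due to Gan, Harris and Sawin \cite{GHS}, by a global method.
\end{remark}

\subsection*{Structure of this paper}
In Section~\ref{sec:L2} we show that Hecke operators preserve Casselman's criterion. For suitable parameters this gives a semisimple category of sheaves with a Hecke action. In Section~\ref{sec:comm} we construct a Lefschetz operator and compute its commutator with Hecke operators. In Section~\ref{sec:rigid} we deduce that the parameter of our semisimple category, taken together with the Lefschetz operator, has finite centralizer. Section~\ref{sec:isolated} proves Theorem~\ref{thm:L2}. In Section~\ref{sec:whit} we show that the Lefschetz operator vanishes on the Whittaker sheaf. For generic $\pi$ this forces the monodromy to be that of $\phi$, and Theorem~\ref{thm:main} follows in Section~\ref{sec:proof}.

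\section{Notation and conventions}\label{sec:notation}

Except in Lemma~\ref{lem:bounded}, $G$ is quasi-split with compact center. Tempered representations have unitary central character. Let $I\subset W$ be the inertia subgroup, $\sigma\in W$ a Frobenius element, and $\Lambda(1)$ the cyclotomic character. We use a finite form of $\LG$ and write $\fg^\vee$ for the Lie algebra of $G^\vee$.

\subsection{Parameters}
A semisimple parameter $\varphi\colon W\to\LG$ makes $\fg^\vee$ a semisimple representation of $W$. Let $\fh$ be its space of invariants, and let $\fv^{\pm}$ be the eigenspaces for $\Lambda(\pm1)$. An invariant form puts $\fv^+$ and $\fv^-$ in duality. The centralizer of $\varphi$ has finitely many orbits on $\fv^+$ \cite[\S4]{Vog}. These orbits classify the Langlands parameters $\phi$ with $\phi^{\sss}=\varphi$, by means of the monodromy operator $N$ \cite[Prop.~2.2]{GR}. We call $\phi$ \textbf{bounded} if $\phi(W)$ is bounded. A discrete $\phi$ is bounded, since a power of $\phi(\sigma)$ lies in $S_\phi$.

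\begin{lemma}\label{lem:orbits}
\begin{enumerate}
\item The monodromy of a bounded parameter lies in the open orbit. Hence a bounded parameter is determined by its semisimplification.
\item Suppose $N\in\fv^+$ and $e\in\fv^-$ commute and have trivial common centralizer in $\fh$. Then $\varphi=\phi^{\sss}$ with $\phi$ discrete. If $e=0$, then $N$ is the monodromy of $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi$ is bounded, then $\fh$ and $\fv^+$ are the weight $0$ and weight $2$ spaces of $\SL_2$ on the $\phi(W)$-invariants of $\fg^\vee$. So $[\fh,N]=\fv^+$, which gives (1).

In (2), the map $z\mapsto([z,N],[z,e])$ embeds $\fh$ in the symplectic space $\fv^+\oplus\fv^-$. The form pulls back to $\langle[z,z'],[N,e]\rangle=0$, so $\dim\fh\le\dim\fv^+$. Therefore the open orbit has finite stabilizers, and the corresponding $\phi$ is discrete. If $e=0$, the orbit of $N$ has dimension $\dim\fh$, so it is the open one.
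\end{proof}

\subsection{Sheaves}
We use the $\ell$-adic realization of the six functors of \cite{Sch}, as in \cite{HHS}. It satisfies excision. On $\Bun_G$ it recovers the category $\cD(G)=\cD_{\mathrm{lis}}(\Bun_G,\Lambda)$ of \cite{FS}, with its Hecke operators. The following facts hold for $G$ and for its Levi subgroups.

\subsubsection{Strata}
There are adjoint pairs $i_{b\sharp}\dashv i_b^*$ and $i_{b!}\dashv i_b^!$. We always use their renormalized versions \cite[Def.~1.1.1]{Han}. An object is \textbf{finite} if it has finitely many nonzero stalks, each of finite length. These four functors and the Hecke operators preserve finiteness (\cite[IX.2]{FS}, \cite[\S1.3]{HHS}). The cone of the natural map $i_{b\sharp}\tau\to i_{b!}\tau$ is supported on proper generizations $b'$ of $b$. These satisfy $|\nu_{b'}|<|\nu_b|$ for a Weyl-invariant Euclidean norm.

\subsubsection{Hecke operators}
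For a representation $V$ of $\LG^J$, the functor $T_V$ takes values in $W^J$-equivariant objects. With the action forgotten, $T_V$ is defined for representations of $G^\vee$, and $T_{V^*}$ is both its left and its right adjoint. The Hecke action extends to an action $*$ of quasi-coherent sheaves on the stack of parameters $\Par=Z^1/G^\vee$ \cite[X.1]{FS}.

Global functions on $\Par$ attach a semisimple parameter to each irreducible representation $\tau$ of $G_b(F)$. It is the composite of $\varphi_\tau$ with ${}^LG_b\to\LG$. These parameters are compatible with parabolic induction, central characters, and maps that induce isomorphisms of adjoint groups \cite[IX.6, IX.7]{FS}. A finite object \textbf{has parameter} $\varphi$ if the maximal ideal of $\varphi$ acts nilpotently on it. Equivalently, all constituents of its stalks have parameter $\varphi$. All the functors above preserve this property.

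\subsubsection{Exponents}
Fix a maximal split torus, and a Weyl-invariant inner product on its real cocharacter space. Levi subgroups are assumed to contain this torus. For a parabolic subgroup $P$ with Levi factor $M$, let $\fa_M$ be the real cocharacter space of the split center of $M$, and let $\fa_P^+\subset\fa_M$ be the open chamber of $P$.

If $b\in B(M)$ is basic and $\tau$ is an irreducible representation of $M_b(F)$, its \textbf{exponent} $\lambda(\tau)\in\fa_M$ is defined by $|\tau(\mu(t))|=|t|^{\langle\lambda(\tau),\mu\rangle}$. A finite object on $\Bun_M$ has exponent $\lambda\in\fa_M$ if the exponents of all constituents of its stalks project to $\lambda$. The exponent is determined by the parameter, so the functors above preserve it.

\subsubsection{Eisenstein series}\label{subsub:eis}
The normalized functors $\Eis_P\colon\cD(M)\to\cD(G)$ are defined by pullback and $!$-pushforward through $\Bun_P$, after a twist by a square root of the modulus character. They are transitive. Suppose $b\in B(M)$ is basic. If $\pm\nu_b$ lies in the closure of $\fa_P^+$, then $P$ determines a parabolic subgroup $P_b$ of $G_b$ with Levi factor $M_b$. Every parabolic subgroup of $G_b$ arises in this way, up to conjugacy. Write $i_{P_b}$ for normalized induction. Up to shift,
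\begin{equation}\label{eq:eis}
\Eis_P(i_{b!}\tau)\cong
\begin{cases}
i_{b!}(i_{P_b}\tau)&\text{if }\nu_b\in\overline{\fa_P^+},\\
i_{b\sharp}(i_{P_b}\tau)&\text{if }-\nu_b\in\overline{\fa_P^+}.
\end{cases}
\end{equation}
See \cite{HI} and \cite[\S2]{HHS}, where the Newton point is the negative of our $\nu_b$.

\section{Square-integrable sheaves}\label{sec:L2}

\subsection{Positive Eisenstein series}
Call $\lambda\in\fa_M$ \textbf{positive for} $P$ if $\langle\lambda,\omega\rangle>0$ for some $\omega\in\fa_P^+$. A \textbf{positive datum} $(P,b,\tau)$ consists of a parabolic subgroup $P$ with Levi factor $M$, a basic $b\in B(M)$, and an irreducible representation $\tau$ of $M_b(F)$ whose exponent is positive for $P$. Put $E(P,b,\tau)=\Eis_P(i_{b!}\tau)$. Let $\cK\subset\cD(G)$ be the thick subcategory generated by these objects.

\begin{lemma}\label{lem:devissage}
Suppose $C\in\cD(M)$ is finite and its exponent is positive for $P$. Then $\Eis_PC$ is an iterated extension of shifts of objects $E(P',b,\tau)$, for positive data with $|\nu_b|$ at most the maximum of $|\nu|$ on the support of $C$.
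\end{lemma}

\begin{proof}
We may assume that $C=i_{b!}\tau$ with $b\in B(M)$ and $\tau$ irreducible. By \eqref{eq:eis} for $M$, this is an Eisenstein series from the centralizer of $\nu_b$. By transitivity, $\Eis_PC$ is a shift of $E(P',b,\tau)$ for some $P'\subset P$. The datum is positive because $\fa_P^+$ lies in the closure of $\fa_{P'}^+$.
\end{proof}

\begin{lemma}\label{lem:filtration}
If $C\in\cD(M)$ is finite of exponent $\lambda$, then $T_V\Eis_PC$ has a finite filtration with graded pieces $\Eis_PC'$, where each $C'$ is finite of exponent $\lambda$. Consequently, $\cK$ is stable under Hecke operators.
\end{lemma}

\begin{proof}
The normalizing twist changes all exponents by the same vector, so we may ignore it. Write $\Hck_G$ for the Hecke stack and $\cS_V$ for the Satake sheaf. By base change, $T_V\Eis_PC$ is the $!$-pushforward of $C\otimes\cS_V$ from $\Bun_P\times_{\Bun_G}\Hck_G$. The semi-infinite orbits of $P$ divide the support into finitely many locally closed pieces, on each of which the modification is one of $P$-bundles. The pushforward from such a piece factors through
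\[
r\colon\Hck_P\longrightarrow\Hck_M\times_{\Bun_M}\Bun_P,
\]
which remembers the modification of $M$-bundles and the target $P$-bundle. After trivializing the target bundle at the leg, $r$ is a base change of $\Gr_P\to\Gr_M$. By the compatibility of the Satake equivalence with constant terms \cite[VI.7, IX.7]{FS}, $r_!\cS_V$ is, up to shift and twist, the Satake sheaf of a summand $V'$ of $V|_{M^\vee}$. So the piece contributes a shift of $\Eis_P(T_{V'}C)$. The last assertion follows from Lemma~\ref{lem:devissage}.
\end{proof}

\subsection{Crossing walls}
The next lemma gives generators of $\cK$ that can be tested on stalks and costalks.

\begin{lemma}\label{lem:wall}
The category $\cK$ is generated, as a thick subcategory, by the following finite objects:
\begin{enumerate}[label=(\alph*)]
\item $i_{b!}\tau$, for irreducible $\tau$ with $\wt(\tau)>0$;
\item $i_{b\sharp}\tau$, for irreducible $\tau$ with $\wt(\tau)<0$;
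\item $i_{b\sharp}(i_{P_b}\tau)$, for positive data $(P,b,\tau)$ with $-\nu_b\in\overline{\fa_P^+}$ and $\langle\lambda(\tau),\nu_b\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
These objects lie in $\cK$ by \eqref{eq:eis}. Let $\cK'$ be the thick subcategory they generate. We show that $E(P,b,\tau)\in\cK'$ for every positive datum. The proof is by induction on $|\nu_b|$, which takes a discrete set of values, and then on $\dim\fa_M$.

Write $\lambda=\lambda(\tau)$ and $\nu=\nu_b$. Choose $\omega\in\fa_P^+$ with $\langle\lambda,\omega\rangle>0$. For small $\varepsilon>0$ put
\[
\omega'=\nu+\varepsilon\omega\ \text{ if }\langle\lambda,\nu\rangle>0,\qquad
\omega'=-\nu+\varepsilon\omega\ \text{ otherwise.}
\]
Then $\langle\lambda,\omega'\rangle>0$, and $\omega'$ lies in a chamber $\fa_{P'}^+$. By \eqref{eq:eis} we have $E(P',b,\tau)\in\cK'$.

Join $\omega$ to $\omega'$ by a generic path in the half-space $\langle\lambda,\cdot\rangle>0$ of $\fa_M$. Suppose the path passes from the chamber of $P_1$ to that of $P_2$. It is enough to show that $E(P_1,b,\tau)\in\cK'$ if and only if $E(P_2,b,\tau)\in\cK'$. The crossing point lies in $\fa_Q^+$, where $Q$ is the parabolic subgroup generated by $P_1$ and $P_2$. Let $L$ be its Levi factor, so that $M$ is a maximal Levi subgroup of $L$. The projection of $\lambda$ to $\fa_L$ is positive for $Q$, and
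\[
E(P_j,b,\tau)=\Eis_QC_j,\qquad C_j=\Eis_{P_j\cap L}(i_{b!}\tau)\in\cD(L).
\]

If $\nu$ is central in $L$, then $C_1$ and $C_2$ are finite length representations on the basic stratum $b$ of $\Bun_L$. Their constituents give positive data for $Q$ with the same $|\nu|$. Since $\dim\fa_L<\dim\fa_M$, both $\Eis_QC_j$ lie in $\cK'$.

Otherwise $C_1$ and $C_2$ are, up to order and shift, the objects $i_{b\sharp}\tau$ and $i_{b!}\tau$ of $\cD(L)$. The cone $C$ of the natural map between them is finite, has the same exponent, and is supported where the slope has norm less than $|\nu|$. By Lemma~\ref{lem:devissage} and induction, $\Eis_QC\in\cK'$.
\end{proof}

Let $\cK^\perp$ consist of the $A\in\cD(G)$ with $\RHom(K,A)=0$ for all $K\in\cK$. Since $\cK$ consists of compact objects, there is a localization functor $\sL\colon\cD(G)\to\cK^\perp$ whose kernel is generated under colimits by $\cK$. Hecke operators preserve this kernel, and by adjunction they preserve $\cK^\perp$. Hence they commute with $\sL$.

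\subsection{Extending discrete series}

\begin{lemma}\label{lem:extension}
Suppose $b$ is basic and $\pi$ is a discrete series representation of $G_b(F)$. On the component of $b$ there is a sheaf $\cF_\pi$ with stalk $\pi$ at $b$, whose other stalks and costalks have finite length, with weights $>0$ and $\le0$ respectively. Any such sheaf is isomorphic to $\sL(i_{b!}\pi)$.
\end{lemma}

\begin{proof}
List the points $b=b_0,b_1,\dots$ of the component so that every initial segment is open. Put $A_0=i_{b!}\pi$. Given $A_{n-1}$, let $C_n$ be the direct summand of positive weight of the finite complex $i_{b_n}^!A_{n-1}$, and let $A_n$ be the cone of $i_{b_n!}C_n\to A_{n-1}$. The stalk of $A_n$ at $b_n$ is $C_n[1]$, and its costalk there has weights $\le0$. Nothing changes at earlier points. So the colimit of the $A_n$ has the required properties.

Now let $\cF$ be any such sheaf. The cone of $i_{b!}\pi\to\cF$ is a colimit of extensions of objects of type (a), so $\sL$ kills it. It remains to check that $\cF\in\cK^\perp$, which we do on the generators of Lemma~\ref{lem:wall}. At nonbasic points the required vanishing follows by adjunction and comparison of central characters. At $b$ only type (c) occurs, and second adjointness gives
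\[
\RHom(i_{P_b}\tau,\pi)=\RHom(\tau,r_{\bar P_b}\pi),
\]
where $r_{\bar P_b}$ is the Jacquet functor for the opposite parabolic subgroup. By Casselman's criterion, the exponents of $r_{\bar P_b}\pi$ pair nonpositively with $\fa_P^+$. So none of them equals $\lambda(\tau)$, and this complex vanishes.
\end{proof}

\begin{definition}
A semisimple parameter $\varphi$ is \textbf{isolated} if, whenever an irreducible tempered representation $\tau$ of some $G_b(F)$ has parameter $\varphi$, the element $b$ is basic and $\tau$ is a discrete series representation. In this case $\cA_\varphi\subset\cD(G)$ denotes the full subcategory of finite direct sums of shifts of the corresponding sheaves $\cF_\tau$.
\end{definition}

\begin{lemma}\label{lem:semisimple}
Suppose $\varphi$ is isolated. Then $\cA_\varphi$ is semisimple and stable under Hecke operators, and each $\cF_\pi$ in it is the unique square-integrable extension of $\pi$.
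\end{lemma}

\begin{proof}
By Lemma~\ref{lem:extension}, $\RHom(\cF_\pi,\cF_{\pi'})=\RHom(i_{b!}\pi,\cF_{\pi'})$. This is zero if the two sheaves lie on different components, and is $\RHom_{G_b(F)}(\pi,\pi')$ otherwise. Higher Ext groups between discrete series representations of a group with compact center vanish \cite{Mey}. So $\cA_\varphi$ is a semisimple thick subcategory.

We claim that $\sL A\in\cA_\varphi$ for every finite $A$ with parameter $\varphi$. It is enough to treat $A=i_{b!}\tau$, and we use induction on $|\nu_b|$. By the induction hypothesis, we may exchange $i_{b!}$ and $i_{b\sharp}$ freely. If $\tau$ is tempered, the claim is Lemma~\ref{lem:extension}. Otherwise $\tau$ is the Langlands quotient of a standard module induced from some $\tau'$ with exponent $\lambda\ne0$. Choose the sign so that $\pm\langle\lambda,\nu_b\rangle\ge0$, and choose $P$ with $\pm\nu_b+\varepsilon\lambda\in\fa_P^+$. Then $(P,b,\tau')$ is positive. By \eqref{eq:eis}, either $i_{b!}$ or $i_{b\sharp}$ takes the standard module into $\cK$. The other constituents of the standard module have the same cuspidal support and strictly shorter Langlands exponents \cite[XI.2.13]{BW}. A second induction proves the claim.

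It follows that $T_V\cF_\pi=\sL(T_Vi_{b!}\pi)$ lies in $\cA_\varphi$.

Finally, suppose $b'$ is not basic and $\tau$ is an irreducible representation of $G_{b'}(F)$ of weight $0$ with parameter $\varphi$. No representation with the same cuspidal support is tempered. So the second induction, with the sign $+$, shows that $i_{b'!}\tau\in\cK$. Hence $\RHom(\tau,i_{b'}^!\cF_\pi)=0$ for all such $\tau$, and the costalks of $\cF_\pi$ have strictly negative weights. Uniqueness is part of Lemma~\ref{lem:extension}.
\end{proof}

\section{A Lefschetz operator and its commutator}\label{sec:comm}

\subsection{A characteristic class of modifications}
Let $D=\mathrm{Div}^1$ be the space of degree one divisors on the curve. It is proper and cohomologically smooth of dimension one. For $x_0\in D$, the restriction of a vector bundle to the divisor $x_0$ has Chern classes in $H^{2j}(-,\Lambda(j))$, where $\Lambda(1)$ is regarded as a local system in the variable $x_0$.

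Fix a faithful representation of $G$ over $F$. For a family $\cE$ of $G$-bundles over a base $Y$, let $\ch_2(\cE)\in H^4(Y\times D,\Lambda(2))$ be the second Chern character of the associated vector bundle. For cocharacters $\eta,\eta'$ of a maximal torus, put
\[
\kappa(\eta,\eta')=\sum_\chi\langle\chi,\eta\rangle\langle\chi,\eta'\rangle,
\]
where $\chi$ runs over the weights of the representation. This form is positive definite and invariant under the Weyl and Galois groups. It extends uniquely to a nondegenerate $\LG$-invariant symmetric tensor $\Omega\in\fg^\vee\otimes\fg^\vee$.

Let $x\colon Y\to D$ be a leg, with graph $\Gamma\subset Y\times D$. The line bundle $\cO(x)$ is trivialized away from $\Gamma$, so its first Chern class lifts to a class $\cl(\Gamma)\in H^2_\Gamma(Y\times D,\Lambda(1))$. This class is nonzero on geometric fibers, because $c_1(\cO(1))$ is the fundamental class of the curve \cite{Far20}. By smoothness of $D$ it is a Thom class, and multiplication by it gives
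\[
H^2(Y,\Lambda(1))\cong H^4_\Gamma(Y\times D,\Lambda(2)).
\]

A modification $\cE\dashrightarrow\cE'$ at $x$ identifies the two bundles away from $\Gamma$. So $\ch_2(\cE')-\ch_2(\cE)$ lifts canonically to the right side, and defines a class $c\in H^2(Y,\Lambda(1))$. The construction depends only on the modification near $\Gamma$, and it is additive under composition. For bundles with a Borel structure it depends only on the associated torus bundles. For a modification of torus bundles of type $\eta$, expanding $\frac12\kappa(c_1,c_1)$ gives
\begin{equation}\label{eq:torus}
c=\kappa\bigl(\eta,c_1(\cE|_x)\bigr)+\tfrac12\kappa(\eta,\eta)\cl(\Gamma)|_\Gamma,
\end{equation}
up to the sign convention for $\eta$.

Cup product with $c$ on the Hecke stack defines a $W$-equivariant morphism
\[
c_V(A)\colon T_VA\longrightarrow T_VA(1)[2],
\]
natural in $A$ and $V$. We write $e_V(A)$ for the same morphism with the action of $W$ forgotten.

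\subsection{The commutator}
Suppose $V$ and $V'$ are representations of $\LG$, and that $\sM=\REnd(T_{V\boxtimes V'}A)$ is a perfect complex. It carries an action of $W\times W$, and $\Omega$ defines a class in $H^0(W,\sM)$ for the diagonal action. Let
\[
\Delta_*\Omega\in H^2(W\times W,\sM(1))
\]
be its Gysin image along the diagonal of $D\times D$. Here and below the twist is on the first leg.

\begin{lemma}\label{lem:comm}
Under the identifications $T_VT_{V'}=T_{V\boxtimes V'}=T_{V'}T_V$, we have
\[
c_V(T_{V'}A)-T_{V'}\bigl(c_V(A)\bigr)=\pm\Delta_*\Omega .
\]
\end{lemma}

\begin{proof}
Let $\Hck^2$ classify modifications at two legs $x_1,x_2$, and let $\cS$ be the Satake sheaf of $V\boxtimes V'$ on it. Let $\Hck^{12}$ and $\Hck^{21}$ classify factorizations in which the modification at $x_1$ comes first, respectively last. Both map to $\Hck^2$, properly on bounded parts and isomorphically where $x_1\ne x_2$. The sheaf $\cS$ is the direct image of a convolution sheaf from either of them. So the class $c$ of the modification at $x_1$ gives two morphisms $c^{12},c^{21}\colon\cS\to\cS(1)[2]$. They induce the two terms on the left side of the formula.

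Where $x_1\ne x_2$, the two modifications at $x_1$ agree near the graph of $x_1$. Hence $c^{21}-c^{12}$ is canonically trivialized there. If $i$ is the inclusion of the locus $x_1=x_2$, we obtain a morphism $i^*\cS\to i^!\cS(1)[2]$. Since $\cS$ is universally locally acyclic over $D\times D$, the target is $i^*\cS=\cS_{V\otimes V'}$. Thus $c^{21}-c^{12}$ is the Gysin image of an endomorphism $\Omega'$ of $\cS_{V\otimes V'}$, natural in $V$ and $V'$. We must show that $\Omega'=\pm\Omega$.

This can be checked on the fibers over geometric points of $\Bun_G\times D$, where $\Omega'$ is an element of $\End_{G^\vee}(V\otimes V')$. Fix the bundle and $x_2$, and let $x_1$ vary near $x_2$. As $c$ is local on the curve, we may split $G$, choose a Borel pair, and trivialize the bundle near $x_2$. By naturality we may assume that $V$ and $V'$ are irreducible representations of $G^\vee$.

Take compactly supported cohomology along the semi-infinite orbits. This turns $\cS$ into a local system in $x_1$ with fiber $\bigoplus V_\eta\otimes V'_{\eta'}$, up to shift. On $\Hck^{12}$, the loci where both modifications preserve the Borel structure, with types $\eta$ and $\eta'$, define a filtration of this local system. It is preserved by $c^{12}$ and has graded pieces $V_\eta\otimes V'_{\eta'}$. The same holds for $\Hck^{21}$ and $c^{21}$. For $x_1\ne x_2$ these loci are open and closed in their semi-infinite orbit, and are the same for both orders. So the decomposition by $(\eta,\eta')$ splits both filtrations. It follows that the diagonal block of $\Omega'$ on $V_\eta\otimes V'_{\eta'}$ can be computed from the associated torus bundles.

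The torus bundle being modified at $x_1$ is trivial for one order, and is $\cO(\eta'x_2)$ for the other. By \eqref{eq:torus}, the difference of the two classes, with its trivialization for $x_1\ne x_2$, is $\pm\kappa(\eta,\eta')$ times the class of the diagonal. Hence $\Omega'$ and $\pm\Omega$ have the same diagonal blocks.

Finally, view an element of $\End_{G^\vee}(V\otimes V')$ as an equivariant map $(\End V)^*\to\End V'$. Its diagonal blocks are its restriction to the zero weight spaces. Every irreducible constituent of $\End V$ has trivial central character, hence a nonzero zero weight space. So the blocks determine the map.
\end{proof}

\subsection{Restrictions of the Gysin class}
Tate duality identifies $R\Gamma(W,\sM(1))[2]$ with the homology complex $C_*(W,\sM)$. In particular it gives a map $H^0(\sM)\to H^2(W,\sM(1))$. There is a similar map for the group $I\times\sigma^\Z$.

\begin{lemma}\label{lem:gysin}
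\begin{enumerate}
\item The restriction of $\Delta_*\Omega$ to $W\times1$ is the image of $\Omega\in H^0(\sM)$. It vanishes on every subgroup $\Z\times1$.
\item The restriction of $\Delta_*\Omega$ to $I\times\sigma^\Z$ is a nonzero multiple of the image of $\Omega\in H^0(\sM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal is a section of the second projection $D\times D\to D$. So Poincar\'e duality along the first factor takes $\Delta_*\Omega$ to the image of $\Omega$ under the natural map $\sM\to C_*(W\times1,\sM)$. This gives the first assertion of (1). The second follows because the class comes from $\tau_{\le0}\sM$, and $\Z$ has cohomological dimension one.

Under duality, restriction from $W$ to $I$ becomes the transfer $C_*(W,\sM)\to C_*(I,\sM)[1]$. Since $W=I\rtimes\sigma^\Z$, assertion (2) reduces to its analogue for $\Z\times\Z$ acting on $C_*(I,\sM)$. That analogue holds because the diagonal of the torus $S^1\times S^1$ meets $\{1\}\times S^1$ transversally in one point.
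\end{proof}

\section{Rigidity of isolated parameters}\label{sec:rigid}

In this section $\varphi$ is isolated, $\cA=\cA_\varphi$, and $A=\cF_\pi$ is a simple object of $\cA$. The category $\cA$ is a direct sum of copies of the category of perfect complexes over $\Lambda$. So an equivariant object of $\cA$ is a finite family of equivariant perfect complexes, and an exact linear endofunctor of $\cA$ is a matrix of perfect complexes.

\subsection{An algebra and an orbit}
Write $\Hom^*$ for the sum of all Ext groups, and put
\[
R=\bigoplus_{V\in\mathrm{Irr}(G^\vee)}V^*\otimes\Hom^*(A,T_VA).
\]
This is a graded algebra with an action of $G^\vee$, and
\begin{equation}\label{eq:R}
\Hom^*(T_VA,T_{V'}A)=\bigl(\Hom(V,V')\otimes R\bigr)^{G^\vee}.
\end{equation}
Composition corresponds to multiplication, and applying a Hecke operator corresponds to tensoring with an identity map. We have $R^{G^\vee}=\Lambda$. Every nonzero element of $\Hom^*(A,T_VA)$ has a left inverse, so the only $G^\vee$-stable ideals of $R$ are $0$ and $R$.

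The spectral action gives a homomorphism from $\cO(Z^1)$ to the center of $R$. Under it, the action of $W$ on $T_VA$ is the universal parameter. By Lemmas~\ref{lem:comm} and~\ref{lem:gysin}(1), $e_V(T_{V'}A)=T_{V'}e_V(A)$. Together with naturality, this shows that the matrix coefficients of $e_V(A)$ are central in $R$. By additivity of $c$, the assignment $V\mapsto e_V(A)$ is a derivation for the tensor product. So it comes from an element of $\fg^\vee\otimes R^2$.

Let $\cO\subset R$ be the central subalgebra generated by the image of $\cO(Z^1)$ and the coefficients of this element. It is finitely generated. A point of $Y=\Spec\cO$ is a pair $(\rho,e)$, where $\rho$ is an $\ell$-adic parameter and $e\in\fg^\vee$. The semisimplification of $\rho$ is $\varphi$, because $\cO(Z^1)^{G^\vee}$ acts on $A$ through $\varphi$. Since $c_V$ is equivariant, $\rho(W)$ acts on $e$ through $\Lambda(-1)$.

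\begin{lemma}\label{lem:orbit}
The scheme $Y$ is integral and has a dense $G^\vee$-orbit. Let $y$ be a point of this orbit, $Z$ its stabilizer, and $R_y$ the fiber of $R$ at $y$. Then $R=\mathrm{Ind}_Z^{G^\vee}R_y$, and $R_y$ is a nonzero $\Z/2$-graded algebra whose only $Z$-stable ideals are $0$ and $R_y$.
\end{lemma}

\begin{proof}
Every nonzero stable ideal of $\cO$ generates the unit ideal of $R$, so a product of two such ideals is nonzero. The nilradical and the minimal primes are stable, so $\cO$ is a domain. For the same reason $R$, viewed as a sheaf on $Y$, is the direct image of its restriction to any nonempty stable open subset. An invariant rational function on $Y$ therefore maps into $R^{G^\vee}=\Lambda$, and is constant. By Rosenlicht's theorem there is a dense orbit, and $R$ is induced from its fiber. The orbit is quasi-affine, so a nonzero $Z$-stable ideal of $R_y$ induces a nonzero stable ideal of $R$. This gives the last assertion.
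\end{proof}

From now on $y=(\rho,e)$ is such a point. By \eqref{eq:R}, we may regard morphisms between Hecke transforms of $A$ as $Z$-invariant matrices over $R_y$.

Fix a faithful representation $V$ of $\LG$. For $z\in\fg^\vee$, taking the trace over the first factor defines $\beta(z)=\tr_V((z\otimes1)\Omega)\in\fg^\vee$. The map $\beta$ is an $\LG$-equivariant linear automorphism of $\fg^\vee$, and it is a scalar on each simple factor.

\subsection{Semisimplicity of Frobenius}

\begin{lemma}\label{lem:frob}
The element $\rho(\sigma)$ is semisimple. Hence $\sigma$ acts semisimply on every $T_{V'}A$.
\end{lemma}

\begin{proof}
On a finite-dimensional $\ell$-adic representation of $W$, the logarithm $X$ of the unipotent part of $\sigma$ commutes with $W$. Perfect complexes with an action of $W$ form the derived category of such representations. So $X$ is a natural endomorphism of all $W$-equivariant objects of $\cA$. It commutes with endofunctors of $\cA$, since these are matrices of complexes.

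For $A'\in\cA$, take the partial trace over $V$, and put
\[
\theta(A')=\tr_V\bigl(X\circ c_V(A')\bigr)\in\Hom_W(A',A'(1)[2]).
\]
This is natural in $A'$. On a simple object it lies in $H^2(W,\Lambda(1))=\Lambda$. So $\theta(A')$ is a semisimple endomorphism of $A'$, and $\theta(A)$ is a scalar. Restrict Lemma~\ref{lem:comm} to $W\times1$, compose with $X$, and take the partial trace. By Lemma~\ref{lem:gysin}(1),
\[
\theta(T_{V'}A)-T_{V'}\theta(A)=\pm\beta(X_\rho)\quad\text{in }\End V'\otimes R_y,
\]
where $X_\rho\in\fg^\vee$ is the logarithm of the unipotent part of $\rho(\sigma)$. The left side is semisimple and the right side is nilpotent. Taking $V'$ faithful gives $X_\rho=0$.
\end{proof}

Thus $\rho$ is conjugate to the $\ell$-adic parameter attached to $\varphi$ and some $N\in\fv^+$. Moreover $e\in\fv^-$ and $[N,e]=0$.

\subsection{The stabilizer is finite}
Choose $\gamma\in I$ with nonzero image in the tame quotient $\Z_\ell(1)$, such that $\rho(\gamma)$ is unipotent. Then $\log\rho(\gamma)$ is a nonzero multiple of $N$.

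We use the following description of $\Z$-equivariant objects of $\cA$. The ring $\Lambda[\Z]$ is hereditary, so such an object is isomorphic to its underlying graded object with the induced automorphism. After choosing such isomorphisms, an equivariant morphism of degree $n$ has the form $g_0+g_1dt$. Here $g_0$ has degree $n$ and is equivariant, while $g_1$ has degree $n-1$ and is taken in the coinvariants. Composition is multiplication, with $dt$ odd and $dt^2=0$. For the group $\gamma^\Z$, the term $g_1$ is thus defined modulo commutators with $N$. We write $ds$ in place of $dt$ for the group $\sigma^\Z$.

On $\gamma^\Z$ we have
\[
c_V(A)=e+v\,dt,\qquad\text{with $v\in\End V\otimes R_y$ odd and $Z$-invariant.}
\]
We call a matrix over $R_y$ \textbf{negligible} if it has the form $[N,a]+[e,a']$, where $N$ and $e$ act on the factor $V$, and $a,a'$ are arbitrary matrices over $R_y$. A matrix is negligible if and only if its product with $z$ has zero trace over $V$, for every $z\in\End V$ that commutes with $N$ and $e$.

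\begin{lemma}\label{lem:v}
The matrix $v$ is negligible.
\end{lemma}

\begin{proof}
Let $f\colon A\to T_{V'}A[n]$ be a morphism. On $\gamma^\Z\times1$ we have $c_V(T_{V'}A)=T_{V'}c_V(A)$, by Lemmas~\ref{lem:comm} and~\ref{lem:gysin}(1). So, by naturality, $T_V(f)=f+f_1dt$ intertwines $e+v\,dt$ with $(e+v\,dt)\otimes1_{V'}$. The coefficient of $dt$ shows that $vf-(-1)^nfv$ is negligible.

For $z\in\End V$ commuting with $N$ and $e$, put $v_z=\tr_V(zv)\in R_y$. The coefficients of the morphisms $f$ span $R_y$. So we have shown that the odd element $v_z$ supercommutes with all of $R_y$. The $v_z$ span a finite-dimensional $Z$-stable space, which therefore generates a nilpotent $Z$-stable ideal. By Lemma~\ref{lem:orbit}, every $v_z$ is zero.
\end{proof}

\begin{lemma}\label{lem:rigid}
The common centralizer of $N$ and $e$ in $\fh$ is zero. Consequently, $\varphi$ is the semisimplification of a discrete parameter.
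\end{lemma}

\begin{proof}
Take $V'$ faithful and restrict Lemma~\ref{lem:comm} to $\gamma^\Z\times\sigma^\Z$. By Lemma~\ref{lem:gysin}(2), the right side becomes $\bar\Omega\,dt\,ds$, where $\bar\Omega$ is a nonzero multiple of an average of conjugates of $\Omega$ by elements of $I\times1$.

By Lemma~\ref{lem:frob}, applied to every simple object of $\cA$, the $\sigma$-equivariant functor $T_{V'}$ is isomorphic to a sum $\bigoplus_\chi T_\chi\otimes\chi$. Here the $T_\chi$ are endofunctors of $\cA$, and $\chi$ runs over characters of $\sigma^\Z$. We obtain two presentations
\[
\bigoplus_\chi T_\chi(T_VA)\otimes\chi\ \cong\ T_{V\boxtimes V'}A\ \cong\ \bigoplus_\chi T_V(T_\chi A)\otimes\chi .
\]
In the first presentation $T_{V'}c_V(A)$ has no $ds$ term. In the second, $c_V(T_{V'}A)$ has none. The isomorphism between the presentations preserves $\chi$. It has the form $g(1+\partial\,ds)$, where $g$ is a $\gamma$-equivariant isomorphism and $\partial=\partial_0+\partial_1dt$ is a $\gamma$-equivariant endomorphism of degree $-1$.

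Work in the first presentation. The terms of the commutator relation without $ds$ say that $g$ intertwines the two Lefschetz operators. The coefficient of $ds$ then says
\[
[\,e+v\,dt,\ \partial_0+\partial_1dt\,]=\pm\bar\Omega^\sigma dt,
\]
where $\bar\Omega^\sigma$ is the part of $\bar\Omega$ that preserves the eigenspaces of $\sigma$ on $V'$. Hence $\partial_0$ commutes with $e$, as well as with $N$, and
\[
\bar\Omega^\sigma=\pm[e,\partial_1]\pm[v,\partial_0]
\]
modulo commutators with $N$. Since $v$ is negligible and $\partial_0$ commutes with $N$ and $e$, the supercommutator $[v,\partial_0]$ is negligible. So $\bar\Omega^\sigma$ is negligible.

Now suppose $z\in\fh$ commutes with $N$ and $e$. Then $\tr_V(z\bar\Omega^\sigma)=0$. Since $z$ commutes with $\rho(I)$, the trace $\tr_V(z\bar\Omega)$ is a nonzero multiple of $\beta(z)$ acting on $V'$. Since $\beta(z)$ commutes with $\rho(\sigma)$, this trace equals $\tr_V(z\bar\Omega^\sigma)$. Thus $\beta(z)=0$, and $z=0$. The last assertion is Lemma~\ref{lem:orbits}(2).
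\end{proof}

\section{Discrete parameters are isolated}\label{sec:isolated}

\begin{lemma}\label{lem:bounded}
Suppose $H$ is any connected reductive $F$-group and $\tau$ is an irreducible tempered representation of $H(F)$. Then $\varphi_\tau$ is the semisimplification of a bounded parameter.
\end{lemma}

\begin{proof}
We use induction on the semisimple rank. By compatibility with parabolic induction, we may assume that $\tau$ is a discrete series representation.

Let $\tau_1$ be a constituent of the restriction of $\tau$ to $H_{\mathrm{der}}(F)$. Then $\varphi_{\tau_1}$ is the projection of $\varphi_\tau$, so the assertion for $\tau$ implies the assertion for $\tau_1$. Conversely, suppose $\varphi_{\tau_1}=\phi_1^{\sss}$ with $\phi_1$ bounded. The restriction of $\phi_1$ to $\SL_2$ lifts uniquely to $H^\vee$, and this lift defines a parameter $\phi$ with $\phi^{\sss}=\varphi_\tau$. It is bounded because $\phi_1$ is bounded and $\tau$ has unitary central character. So the assertions for $\tau$ and $\tau_1$ are equivalent.

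Choose an anisotropic maximal torus $T\subset H_{\mathrm{der}}$. By the previous paragraph, we may replace $H$ with $(H_{\mathrm{der}}\times T)/Z(H_{\mathrm{der}})$. This group has connected anisotropic center. So it is $G_b$ for a basic $b$ and a quasi-split $G$ with compact center.

If $\varphi_\tau$ is isolated, apply Lemma~\ref{lem:rigid}. If not, then $\varphi_\tau$ is the parameter of a tempered representation of an inner form of a proper Levi subgroup of $G$, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
Suppose $\phi^{\sss}$ is not isolated. Then it is the parameter of a tempered representation of an inner form of a proper Levi subgroup $M$. By Lemma~\ref{lem:bounded}, it is the semisimplification of a bounded parameter $\phi'$ that factors through ${}^LM$. By Lemma~\ref{lem:orbits}(1), $\phi'$ is conjugate to $\phi$, which contradicts discreteness. So $\phi^{\sss}$ is isolated, and Lemma~\ref{lem:semisimple} applies.
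\end{proof}

\section{The Whittaker sheaf}\label{sec:whit}

Let $U$ be the unipotent radical of a Borel subgroup of $G$. A generic character of $U(F)$ has the form $\psi=\psi_F\circ\chi$, where $\psi_F$ is a nontrivial character of $F$ and $\chi\colon U\to\mathbb{G}_a$ is nonzero on each absolute simple root group. Put $\cW=i_{1!}(\mathrm{ind}_{U(F)}^{G(F)}\psi)$. This is the $!$-pushforward of the local system $\psi$ on $\Bun_U=[*/U(F)]$.

\begin{lemma}\label{lem:whit}
Let $\vartheta$ be the short dominant root of a simple factor of $G^\vee$, and let $V$ be the irreducible representation with highest weight $\vartheta$. Then $e_V(\cW)=0$.
\end{lemma}

\begin{proof}
The nonzero weights of $V$ are the short roots of the simple factor. The dimension $r$ of the zero weight space $V_0$ is the number of its short simple roots. Also, $V$ is self-dual.

Put the leg at a geometric point, and let $t$ be a uniformizer of $B_\dR^+$. As in Lemma~\ref{lem:filtration}, the semi-infinite orbits give a filtration of $T_V\cW$ indexed by the weights of $V$. It is preserved by $e_V$. By \eqref{eq:torus}, the restriction of $c$ to each orbit is pulled back from the leg, so $e_V$ vanishes on each graded piece. It is therefore enough to show that at most one piece is nonzero.

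Each piece is a pushforward through the stack of target Borel bundles. Locally for the $v$-topology on that stack, the map to it is a product, whose fiber is an orbit $S_\mu=t^\mu LU/L^+U$ for a weight $\mu$ of $V$. So the piece vanishes provided that
\[
K_\mu=R\Gamma_c(S_\mu,\cS_V\otimes h^*\cL)
\]
vanishes. Here $h(t^\mu u)=\chi(u)\in B_\dR/B_\dR^+$, and $\cL$ is the character sheaf obtained from $\psi_F$ and the fundamental exact sequence. The restriction of $\cL$ to the line $t^{-1}B_\dR^+/B_\dR^+=\A^1$ is nontrivial, because the $F$-torsor $H^0(\cO(1))\to\A^1$ is connected. In particular $R\Gamma_c(\A^1,\cL)=0$.

Suppose $\langle\alpha,\mu\rangle>0$ for a simple root $\alpha$ of $G$. The connected group $U_\alpha(t^{\langle\alpha,\mu\rangle-1}B_\dR^+)$ acts on $S_\mu$ and preserves $\cS_V$. It translates $h$ through the line above. Hence $K_\mu=0$. Only $\mu=-\vartheta$ and $\mu=0$ remain, and we show that $K_0=0$.

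Let $h_\alpha$ be the coordinate of $S_0\cap\Gr_{\le\vartheta}$ along the simple root $\alpha$, so that $h=\sum h_\alpha$. The projection of a point of this space to the Grassmannian of a standard Levi subgroup is a limit of torus translates. So its relative position there is either $0$ or a coroot of the Levi subgroup that is a weight of $V$.

Apply this to Levi subgroups of semisimple rank one. We find that $h_\alpha$ has at most a simple pole, and vanishes unless $\alpha^\vee$ is a weight of $V$. Now apply it in semisimple rank two, to distinct $\alpha,\alpha'$ whose coroots are weights of $V$. We find that $h_\alpha$ and $h_{\alpha'}$ cannot both be nonzero. In type $A_1\times A_1$ this holds because $\alpha^\vee+\alpha'^\vee$ is not a coroot. In type $A_2$, a unipotent matrix and its inverse both have at most simple poles, and so the product of its two superdiagonal entries does too.

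Thus $(h_\alpha)$ maps $S_0\cap\Gr_{\le\vartheta}$ to the union of the coordinate axes of $\A^r$. Let $\cG$ be the $!$-pushforward of $\cS_V$. The further pushforward of $\cG$ to the $\alpha$-axis is a constant term for a Levi subgroup of semisimple rank one. Under the corresponding $\SL_2$, the string of $V$ through the weight $0$ consists of the adjoint representation and $r-1$ trivial ones. So this pushforward is the sum of $\Lambda[2]$ and a sheaf supported at the origin. Hence $\cG$ is $\Lambda[2]$ on each punctured axis.

We also know that $R\Gamma_c(\cG)=V_0$, in degree $0$. Each punctured axis contributes $H^1_c$ in degree $-1$ and $H^2_c$ in degree $0$. The group $H^2_c$ maps onto the zero weight space of the adjoint summand just mentioned. These $r$ lines span $V_0$, because $V$ is irreducible. The excision sequence now shows that the stalk of $\cG$ at the origin is $\Lambda^r[2]$, and that it maps isomorphically to the sum of the groups $H_c^1$. This map is the specialization map. Therefore $\cG$ is the direct sum of the sheaves $\Lambda[2]$ on the $r$ closed axes, and $K_0=R\Gamma_c(\A^1,\cL)^r[2]=0$.
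\end{proof}

\section{A proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\phi$ and $\pi$ be as in Theorem~\ref{thm:main}. The parameter $\varphi=\phi^{\sss}$ is isolated, so Section~\ref{sec:rigid} applies to $A=\cF_\pi$. We keep its notation.

\begin{lemma}\label{lem:ezero}
We have $e=0$, and $\rho$ is conjugate to $\phi_\ell$.
\end{lemma}

\begin{proof}
Suppose $e\ne0$. Since $e\in\fv^-$ lies in the derived subalgebra of $\fg^\vee$, it acts nontrivially on some $V$ as in Lemma~\ref{lem:whit}. By adjunction, $e_V$ gives a natural transformation $\xi\colon\mathrm{id}\to T_{V^*\otimes V}[2]$. It is nonzero on $A$. As $A$ is a simple object of a semisimple category, $\xi(A)$ has a left inverse.

Since $\pi$ is generic and unitary, there is a nonzero morphism $f\colon\cW\to A$ for a suitable $\psi$. Then $\xi(A)\circ f\ne0$. By naturality, this morphism factors through $\xi(\cW)$, which is zero by Lemma~\ref{lem:whit}. This contradiction shows that $e=0$. The second assertion follows from Lemmas~\ref{lem:rigid} and~\ref{lem:orbits}.
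\end{proof}

The map $\mathrm{ad}\,N\colon\fh\to\fv^+$ is bijective. So $\fg^\vee\circ\phi_\ell$ has no $W$-cohomology, and the orbit of $\phi_\ell$ is open in $Z^1$. Let
\[
u\colon BS_\phi\longrightarrow\Par
\]
be the corresponding open immersion.

\begin{lemma}\label{lem:local}
The natural map $A\to u_*\cO*A$ is an isomorphism.
\end{lemma}

\begin{proof}
Work on the connected component of $Z^1$ that contains $\phi_\ell$, which supports $A$. Choose a finite-dimensional $G^\vee$-stable space $E$ of functions that cuts out the complement of the orbit. Let $\mathrm{Kos}$ be the Koszul complex of $E\otimes\cO\to\cO$. The induced map $T_EA\to A$ is nonzero, because $E$ does not vanish at $y$. So it is split surjective. Applying $\mathrm{Kos}*-$ gives a split surjection onto $\mathrm{Kos}*A$. This surjection is also zero, since $E$ acts null-homotopically on its Koszul complex. Hence $\mathrm{Kos}*A=0$. The fiber of $\cO\to u_*\cO$ is generated under colimits by twists of $\mathrm{Kos}$, so it kills $A$ as well.
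\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:Kottwitz}]
For a representation $\delta$ of $S_\phi$, put $\cF_\delta=u_*\delta*A$. Let $\cF_\phi$ be the sheaf obtained in this way from the regular representation $\cO(S_\phi)$. It carries a commuting action of $S_\phi$ and decomposes as stated. By Lemma~\ref{lem:local}, $\cF_1=\cF_\pi$.

The Hecke operator $T_V$, with its $W^J$-action, is the action of the tautological bundle attached to $V$ on $\Par$. The restriction of this bundle to $BS_\phi$ is $V\circ\phi_\ell^J$. By the projection formula,
\[
T_V\cF_\delta=u_*\bigl((V\circ\phi_\ell^J)\otimes\delta\bigr)*A .
\]
For the regular representation this gives assertion (1), with all its compatibilities. For $\delta=1$ it gives the isomorphism of Corollary~\ref{cor:Kottwitz}. The rest of the corollary holds because $\phi$ is bounded.

Every irreducible $\delta$ occurs in some $V|_{S_\phi}$. So $\cF_\delta$ is a summand of $T_VA$, and lies in $\cA$ by Theorem~\ref{thm:L2}. It is nonzero, because $A$ is a summand of $u_*\delta^**\cF_\delta$. This proves (2), apart from the claim that the shifts depend only on $\pi'$.

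Since $e=0$, the algebra $R_y$ is $\Z$-graded. By \eqref{eq:R}, each of its finitely many $S_\phi$-isotypic components is finite-dimensional. By Lemma~\ref{lem:orbit}, its radical is zero. So $R_y$ is a product of matrix algebras, and the derivation defining its grading is $\mathrm{ad}\,a$ for a unique $a$ that has trace zero in each factor. By uniqueness, $a\in R_y^{S_\phi}=\Lambda$. Hence $R_y$ is concentrated in degree $0$, and so are all the groups $\Hom^*(T_VA,T_{V'}A)$. It follows that each $\cF_{\pi'}$ occurs in the Hecke transforms of $A$ with only one shift $n(\pi')$.

Finally, Verdier duality exchanges stalks with the contragredients of costalks. So it takes a square-integrable extension of $\pi'$ to one of the contragredient of $\pi'$. It also takes Hecke transforms of a sheaf to Hecke transforms of its dual \cite[IX.2]{FS}. If $\pi$ and $\pi'$ are self-dual, then by uniqueness $\cF_\pi$ and $\cF_{\pi'}$ are self-dual. In that case $\cF_{\pi'}$ occurs with both shifts $\pm n(\pi')$, and so $n(\pi')=0$. This proves (3).
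\end{proof}

\end{document}
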